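\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\Ball}{\mathsf B}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The weak limit of frustrated Ising models\\ on sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the antiferromagnetic Ising model and the Viana--Bray spin glass on the Erd\H{o}s--R\'enyi graph of constant mean degree. We prove that the Gibbs measure has a local weak limit at every temperature and external field, and that spatial averages of local functions concentrate. The same holds for the antiferromagnetic Potts model and the hard-core model. For soft interactions, every sequence of M\'ezard--Parisi trials that attains the free energy has this local limit. For the Ising models in zero field, and in any field if the couplings have a continuous law, we deduce that the overlaps converge in distribution, satisfy the Ghirlanda--Guerra identities, and are ultrametric in absolute value. No perturbation is added to the Hamiltonian, and no temperature is excluded.
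\end{abstract}

\section{Introduction}

Let $G_n$ be the Erd\H{o}s--R\'enyi graph on $[n]=\{1,\dots,n\}$ with edge probability $c/n$, and give its edges i.i.d.\ couplings $J_{ij}$ of finite variance. The \emph{Ising model} with inverse temperature $\beta>0$ and field $B\in\mathbb R$ is the random measure on $\{+1,-1\}^n$ given by
\begin{equation}\label{eq:ising}
\mu_n(x)=\frac1{Z_n}\exp\Big\{\beta\sum_{(i,j)\in G_n}J_{ij}x_ix_j+B\sum_{i=1}^nx_i\Big\}.
\end{equation}
We call it \emph{frustrated} if $\theta=\tanh(\beta J)$ satisfies $(-1)^r\E\,\theta^r\ge0$ for every $r\ge1$. The main examples are the antiferromagnet, where $J=-1$, and the spin glass of Viana and Bray \cite{VB}, where $J$ is symmetric.

Two questions about $\mu_n$ are basic. What does a sample look like near a typical vertex? How do independent samples sit relative to each other?

For the ferromagnet on graphs that are locally a regular tree, the first question was answered by Dembo and Montanari \cite{DM} for $B\ne0$ and by Montanari, Mossel and Sly \cite{MMS} for $B=0$. Among the uncountably many Gibbs measures on the tree, the finite graph selects the plus measure, the minus measure, or their even mixture. Basak and Dembo \cite{BD} treated irregular trees, and Basak, Dembo and Sly \cite{BDS} treated the ferromagnetic Potts model. These proofs rely on monotonicity.

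Frustrated models are not monotone, and the cavity method \cite{MP} predicts a hierarchy of many states at low temperature. Their free energy converges \cite{GT,BGT,Gam}, and the M\'ezard--Parisi formula for its limit was proved in 2026; see \cite{Pan26}, and the work of Panchenko and of OpenAI on Ising spins cited there. Much less is known about the measure. Local limits have been found in replica symmetric regimes \cite{CEJ,Shr}, and for regular NAE-SAT with long clauses in its condensation regime \cite{SS}, where the overlap is also understood \cite{NSS}. The general structure theorems \cite{Pan15,CP,Pan26} describe limit points after a perturbation or a pinning of the model. Such modifications have little effect on the free energy, but they may change the Gibbs measure. In particular, Panchenko's ultrametricity theorem \cite{PanU} assumes the Ghirlanda--Guerra identities \cite{GG}. These are known for generic mixed $p$-spin models \cite{Pan10}, and are usually obtained elsewhere by adding interactions of all orders to the Hamiltonian.

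We answer both questions for the measure \eqref{eq:ising} itself. First, for every frustrated model and all $c,\beta,B$, there is a Gibbs measure $\nu$ on the Poisson Galton--Watson tree such that
\begin{equation}\label{eq:intro1}
\mu_n\longrightarrow\nu\qquad\text{locally}.
\end{equation}
Second, let $x^1,x^2,\dots$ be independent samples from $\mu_n$ and let $R_{ll'}=n^{-1}\sum_ix_i^lx_i^{l'}$ be their overlaps. For $B=0$ we prove that the array $(|R_{ll'}|)$ converges in law, and that for every $\eta>0$
\begin{equation}\label{eq:intro2}
\E\,\mu_n^{\otimes3}\big\{|R_{12}|\ge\min(|R_{13}|,|R_{23}|)-\eta\big\}\longrightarrow1 .
\end{equation}
To our knowledge, neither statement was known at all temperatures for an unperturbed diluted spin glass.

The second result follows from the first. The graph already contains a positive density of stars of every degree, and summing out the center of a star produces an interaction among all its leaves. The diluted model therefore carries its own generic perturbation.

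\section{Definitions and main results}

\subsection{Repulsive spin systems}

Fix $c>0$, a finite set $\cX$ of spins, and a weight $\lambda:\cX\to(0,\infty)$. Let $K$ be a random symmetric matrix indexed by $\cX$ whose entries satisfy $\|K\|:=\max_{a,b}|K(a,b)|\le1$. Each edge $e$ carries an independent copy $K_e$ of $K$, and we put $\psi_e=1-K_e$ entrywise. The Gibbs measure on $G_n$ is
\[
\mu_n(x)\propto\prod_{i=1}^n\lambda(x_i)\prod_{e=(i,j)\in G_n}\psi_e(x_i,x_j),\qquad x\in\cX^n .
\]

\begin{definition}
The system is \emph{repulsive} if the matrix $\cK_r=\E K^{\otimes r}$, indexed by $\cX^r$, is positive semidefinite for every $r\ge1$, and one of the following holds.
\begin{itemize}
\item It is \emph{soft}: $\xi=-\log(1-\|K\|)$ satisfies $\E\xi^2<\infty$.
\item It is the \emph{hard-core model}: $\cX=\{0,1\}$ and $K(a,b)=ab$.
\end{itemize}
\end{definition}

Positivity conditions of this type are standard in the interpolation method \cite{PT,Gam}. The Ising model has $K(a,b)=-\theta ab$ and $\xi\le2\beta|J|$, so it is repulsive exactly when it is frustrated. The antiferromagnetic Potts model, with $K(a,b)=(1-e^{-\beta})\ind\{a=b\}$, is also repulsive.

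\subsection{Local weak convergence and overlaps}

Let $\Ball_i(r)$ be the subgraph induced by the vertices within distance $r$ of $i$. A \emph{local function} of radius $r$ is a bounded measurable function $f$ of a rooted graph of radius at most $r$, with spins on its vertices and matrices on its edges, that is invariant under isomorphisms. We write $f_i(x)$ for its value on $\Ball_i(r)$.

The graph $G_n$ converges locally to the Galton--Watson tree with Poisson$(c)$ offspring. By the \emph{marked tree} we mean this tree with independent copies of $K$ on its edges.

A symmetric random array $(q_{ll'})_{l\ne l'}$ satisfies the \emph{Ghirlanda--Guerra identities} if, for every $k\ge2$, every bounded measurable function $f$ of $(q_{ll'})_{l<l'\le k}$, and every bounded measurable $g$,
\begin{equation}\label{eq:GG}
\E\big[f\,g(q_{1,k+1})\big]=\frac1k\,\E f\;\E g(q_{12})+\frac1k\sum_{l=2}^k\E\big[f\,g(q_{1l})\big].
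\end{equation}

\begin{thm}\label{thm:main}
Consider a repulsive system on $G_n$.
\begin{enumerate}
\item[I.] There is a joint law $\nu$ of the marked tree and a spin configuration on it with the following property. For every local function $f$ and every $\eta>0$ there is $\kappa>0$ such that, with probability tending to one,
\begin{equation}\label{eq:conc}
\mu_n\Big\{\Big|\frac1n\sum_{i=1}^nf_i(x)-\nu(f)\Big|>\eta\Big\}\le e^{-\kappa n}.
\end{equation}
Given the marked tree, the law of the spins under $\nu$ is almost surely a Gibbs measure.

\item[II.] Suppose that the system is a frustrated Ising model, and that either
\begin{enumerate}
\item[(a)] $B=0$ and $\PP(J\ne0)>0$, in which case put $q_{ll'}=|R_{ll'}|$; or
\item[(b)] $B\ne0$ and the support of $J$ has a finite accumulation point, in which case put $q_{ll'}=R_{ll'}$.
\end{enumerate}
Then, under $\E\mu_n^{\otimes\infty}$, the array $(q_{ll'})_{l\ne l'}$ converges in law. The limit satisfies \eqref{eq:GG}, and $q_{12}\ge\min(q_{13},q_{23})$ almost surely. Its law is the limit of Ruelle probability cascades determined by the law $\zeta$ of $q_{12}$.
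\end{enumerate}
\end{thm}

Part I implies local convergence on average in the sense of \cite{MMS}. In part II, $\zeta$ is a function of $\nu$; its moments are recovered from \eqref{eq:moments} below.

Our second theorem identifies $\nu$ with the prediction of M\'ezard and Parisi. We use the trials of \cite{Pan26}. A \emph{trial} $\ft$ consists of a Ruelle probability cascade $(w_\alpha)_{\alpha\in\mathbb N^h}$ of finite depth $h$, and a measurable map from $[0,1]^h$ to the probability measures on $\cX$. A \emph{site} is the array $m=(m_\alpha)$ obtained as follows. Put independent uniform variables on the non-root vertices of the cascade tree, and apply the map to the variables on the path to $\alpha$. Different sites are independent of each other and of the weights. Extend $\psi$ to probability measures by linearity in each argument, and set
\begin{equation}\label{eq:MP}
\cP(\ft)=\E\log\sum_\alpha w_\alpha\sum_{a\in\cX}\lambda(a)\prod_{e=1}^{d}\psi_e(a,m^e_\alpha)
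-\frac c2\,\E\log\sum_\alpha w_\alpha\,\psi(m_\alpha,m'_\alpha),
\end{equation}
where $d$ is Poisson$(c)$ and $m,m',m^1,m^2,\dots$ are sites.

A trial predicts a law $\nu_\ft^r$ for the ball of radius $r$. Take that ball in the marked tree, and attach a fresh site $m^e$ to every edge $e$ that leaves it, at a vertex $u(e)$ say. Sample $(\alpha,x)$ with probability proportional to $w_\alpha\prod_e\psi_e(x_{u(e)},m^e_\alpha)$ times the Gibbs weight of $x$ inside the ball, and forget $\alpha$. Finally, let $\phi$ be the limit of $n^{-1}\E\log Z_n$, where $Z_n$ is the normalizing constant for the weights $\lambda$ and $\psi_e$.

\begin{thm}\label{thm:MP}
Consider a soft repulsive system, and trials $\ft_j$ with $\cP(\ft_j)\to\phi$. Then $\nu^r_{\ft_j}(f)\to\nu(f)$ for every local function $f$ of radius $r$.
\end{thm}

One always has $\cP(\ft)\ge\phi$ \cite{FL,PT}. Panchenko \cite[Section 2]{Pan26} proves that $\inf_\ft\cP(\ft)\le\phi$ when $\lambda$ is constant and $\max_{a,b}|\log\psi(a,b)|$ has all exponential moments. Hence such trials exist for the antiferromagnetic Potts model, and for the zero-field Ising models with bounded or Gaussian couplings. Theorem~\ref{thm:main} does not use this result. We prove Theorem~\ref{thm:MP} in Section~\ref{sec:MP}.

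\subsection{Examples and remarks}

Case (a) of Theorem~\ref{thm:main} covers the antiferromagnet and every Viana--Bray model of finite variance, including $J=\pm1$. Case (b) covers Gaussian couplings in any field. Part I covers random independent sets at every fugacity.

Some assumption on the interaction is needed. For the zero-field ferromagnet at low temperature, the magnetization does not concentrate, so \eqref{eq:conc} fails. The randomness of the graph also matters. On a bipartite graph the zero-field antiferromagnet is a ferromagnet after a change of signs, however tree-like the graph may be. Results for frustrated models on arbitrary locally tree-like graphs are known at high temperature \cite{MR}.

We do not determine the support of $\zeta$. We also do not prove convergence of the law of the random marginal of $\mu_n$ on a ball, which is the stronger mode of convergence considered in \cite{MMS}. Our proofs are for Erd\H{o}s--R\'enyi graphs. The proof of part II uses vertices of small degree, and does not apply to the Sherrington--Kirkpatrick model.

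\subsection{Proof strategy}

The passage from differentiability of the free energy to concentration, and then to \eqref{eq:GG}, follows the treatment of mixed $p$-spin models in \cite{Tal,Pan10,AC}. Identities that follow from concentration of the energy in diluted models were studied in \cite{DSF}. The interpolation we use is that of \cite{FL,GT,BGT}. We need differentiability in every local direction, however, and a local perturbation destroys the positivity on which interpolation rests. The argument runs as follows.

\begin{enumerate}
\item Suppose that a local average can take two different values at no cost in free energy. Take a disjoint union of systems, half of them weakly tilted towards each value.
\item Replace a small fraction of the edges by edges between the systems. The two values persist, by convexity in the tilt.
\item Local averages are functions of the multi-replica statistics, so these statistics must differ between the systems. By repulsion, mixing the systems then raises the free energy by an amount that does not vanish with the tilt. This is impossible, and part I follows.
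\item Apply part I to stars with $p$ arms. Varying the arms and continuing analytically, we make their couplings infinitesimal. The term linear in each coupling gives \eqref{eq:GG} for $g(q)=q^p$, modulo the same identities for lower powers.
\end{enumerate}

\section{Proof of the main theorem}\label{sec:main}

Throughout, $\la\cdot\ra$ denotes the average over independent replicas from the Gibbs measure under discussion. The lemmas of this section are proved in Section~\ref{sec:lemmas}.

\subsection{The tilted free energy}\label{sec:tilt}

A \emph{pattern} $T$ of radius $r$ is a finite rooted tree of depth at most $r$, with a specified number of dangling edges at each vertex of depth $r$. A vertex $i$ of a multigraph \emph{has pattern $T$} if $\Ball_i(r)$ is isomorphic to $T$, with the edges that leave the ball corresponding to the dangling edges.

Fix a pattern $T$. Fix also a measurable function $F$ of the spins of $T$ and the matrices on its non-dangling edges, with $|F|\le1$ and invariant under the automorphisms of the pattern. Define the \emph{test function} $V_i(x)$ to be the value of $F$ on $\Ball_i(r)$ if $i$ has pattern $T$, and zero otherwise. Constants $C$, and those implicit in $O(\cdot)$, depend only on $c$, the spin system and $T$.

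For a multigraph $G$ with signs $s_i\in\{+1,-1\}$ on its vertices, put
\[
Z_G(\eps)=\sum_x\prod_i\lambda(x_i)\prod_{e=(i,j)\in G}\psi_e(x_i,x_j)\,\exp\Big\{\eps\sum_is_iV_i(x)\Big\}.
\]
All signs are $+1$ unless stated otherwise. Let $\widehat G_n$ be the multigraph on $[n]$ that has Poisson$(cn/2)$ edges with independent uniform endpoints, and let
\[
\phi_n(\eps)=\frac1n\,\E\log Z_{\widehat G_n}(\eps).
\]

\begin{lemma}\label{lem:basic}
Let $|\eps|\le1$.
\begin{enumerate}
\item[(a)] Adding one edge, or changing one spin, changes $\sum_is_iV_i(x)$ by at most $C$.
\item[(b)] Let $e=(u,v)$ be a new edge. Then $|\la K_e(x_u,x_v)\ra|\le1-e^{-\xi_e}$, where for the hard-core model $\xi_e$ denotes a suitable constant. Adding $e$ changes $\log Z_G(\eps)$ by $\log\la\psi_e(x_u,x_v)\ra+O(\eps)$.
\item[(c)] We have $n^{-1}\log Z_{G_n}(\eps)-\phi_n(\eps)\to0$ in $L^1$.
\end{enumerate}
\end{lemma}

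Now partition $[N]$ into blocks $b$, with signs that are constant on each block. For $t\in[0,1]$ and $u$ in block $b$, put
\[
M_t(u,v)=(1-t)\frac{\ind\{v\in b\}}{|b|}+\frac tN .
\]
This is a symmetric stochastic matrix. Let $G(t)$ have an independent Poisson number of edges, of mean $\frac c2M_t(u,v)$, for each ordered pair $(u,v)$. Set
\[
\Phi(t,\eps)=\frac1N\,\E\log Z_{G(t)}(\eps).
\]
Thus $G(0)$ is a disjoint union of copies of the graphs $\widehat G_{|b|}$, and $G(1)=\widehat G_N$.

For a finite set $A$ of replicas, let $Q_A^b$ be the empirical distribution of $(x_v^l)_{l\in A}$ over $v\in b$, and let $Q_A$ be the same distribution over all $v\in[N]$. Write $Q_r^b$ and $Q_r$ when $A=[r]$. For a vector $y$ indexed by $\cX^r$, put $|y|_r^2=y^{\mathsf T}\cK_ry$. Define
\[
D(t,\eps)=\sum_{r\ge1}\frac1r\sum_b\frac{|b|}N\,\E\big\la|Q_r^b-Q_r|_r^2\big\ra\ \ge0,
\]
where the Gibbs measure is the tilted one on $G(t)$.

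\begin{lemma}\label{lem:interp}
For $|\eps|\le1$ we have $\big|\partial_t\Phi(t,\eps)-\frac c2D(t,\eps)\big|\le C|\eps|$.
\end{lemma}

Taking $\eps=0$ and two blocks recovers the known superadditivity of $n\phi_n(0)$. Therefore
\begin{equation}\label{eq:fekete}
\lim_n\phi_n(0)=\sup_n\phi_n(0)=\phi,\qquad\text{and}\qquad\Phi(t,0)\le\phi_N(0)\le\phi .
\end{equation}
The next lemma says that blocks with the same multi-replica statistics have the same local averages.

\begin{lemma}\label{lem:cavity}
For every $\eta>0$ there is $\delta>0$ with the following property. Suppose that $\sum_is_i=0$, every block has size at least $1/\delta$, $|\eps|\le\delta$, and $D(t,\eps)\le\delta$. Then $|\partial_\eps\Phi(t,\eps)|\le\eta$. The choice of $\delta$ does not depend on $t$ or on the partition.
\end{lemma}

\subsection{Existence of the local limit}

The function $\bar\phi(\eps)=\limsup_n\phi_n(\eps)$ is convex and $1$-Lipschitz, and $\bar\phi(0)=\phi$.

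\begin{prop}\label{prop:diff}
The function $\bar\phi$ is differentiable at $0$.
\end{prop}

\begin{proof}
Let $v_-\le v_+$ be its one-sided derivatives at $0$, and suppose that $\Delta=v_+-v_->0$. For $\eps\in(0,1)$, convexity allows us to choose $n_1,n_2\ge1/\eps$ with
\[
\phi_{n_1}(\eps)\ge\phi+\eps v_+-\eps^2,\qquad\phi_{n_2}(-\eps)\ge\phi-\eps v_--\eps^2 .
\]
The two sizes need not be comparable. Take $n_2$ blocks of size $n_1$ with sign $+1$, and $n_1$ blocks of size $n_2$ with sign $-1$. Then $\sum_is_i=0$, and
\[
\Phi(0,\eps)=\tfrac12\big(\phi_{n_1}(\eps)+\phi_{n_2}(-\eps)\big)\ge\phi+\tfrac12\eps\Delta-\eps^2 .
\]
Since $D\ge0$, Lemma~\ref{lem:interp} gives $\Phi(t,\eps)\ge\Phi(0,\eps)-C\eps t$. By convexity in $\eps$ and \eqref{eq:fekete},
\begin{equation}\label{eq:gap}
\partial_\eps\Phi(t,\eps)\ge\frac{\Phi(t,\eps)-\Phi(t,0)}\eps\ge\frac\Delta2-\eps-Ct .
\end{equation}
Choose $t_0\in(0,1]$, independent of $\eps$, with $Ct_0\le\Delta/4$.

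On the other hand, $\Phi(1,\eps)\le\Phi(1,0)+\eps\le\phi+\eps$. Integrating Lemma~\ref{lem:interp} gives
\[
\frac c2\int_0^1D(t,\eps)\,dt\le\Phi(1,\eps)-\Phi(0,\eps)+C\eps\le(C+2)\eps .
\]
Hence there is $t_\eps\le t_0$ with $D(t_\eps,\eps)\le2(C+2)\eps/(ct_0)$. Lemma~\ref{lem:cavity} now shows that $\partial_\eps\Phi(t_\eps,\eps)\to0$ as $\eps\to0$. But this derivative is at least $\Delta/4-\eps$ by \eqref{eq:gap}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part I]
Put $v(V)=\bar\phi'(0)$. Given $\eta>0$, choose $\eps\in(0,1)$ with $\bar\phi(\eps)\le\phi+\eps(v(V)+\eta/4)$. By Markov's inequality and Lemma~\ref{lem:basic}(c), with probability tending to one,
\[
\mu_n\Big\{\frac1n\sum_iV_i\ge v(V)+\eta\Big\}\le e^{-\eps n(v(V)+\eta)}\,\frac{Z_{G_n}(\eps)}{Z_{G_n}(0)}\le e^{-\eps\eta n/2}.
\]
The lower tail is bounded in the same way, using $-\eps$. So \eqref{eq:conc} holds for test functions, with $v(V)$ in place of $\nu(f)$.

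For a fixed pattern, the map $F\mapsto v(V)$ is linear and positive. If $F$ does not depend on the spins, the law of large numbers for neighborhoods in $G_n$ shows that $v(V)$ is the expectation of $V$ at the root of the marked tree. The map is thus dominated by a finite measure, and so it is integration against a measure. Summing over patterns of radius $r$ gives a probability law $\nu^r$ on balls with spins.

For any $\eta>0$, finitely many patterns account for all but $\eta n$ vertices of $G_n$, with probability tending to one. This event does not involve $x$. Hence \eqref{eq:conc} holds for every local function of radius $r$, with limit $\nu^r(f)$. In particular the laws $\nu^r$ are consistent, and they define $\nu$.

Finally, let $f$ be a local function. Let $f'_i$ be obtained from $f_i$ by averaging the spins in $\Ball_i(r)$ under their Gibbs distribution given all other spins. Then $f'$ is again local, and $\mu_n(f_i)=\mu_n(f'_i)$. Thus $\nu(f)=\nu(f')$ for all $f$ and $r$, which are the DLR conditions.
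\end{proof}

\subsection{The Ghirlanda--Guerra identities}\label{sec:GG}

We now consider the Ising model on $G_n$, and $\la\cdot\ra$ refers to $\mu_n$. Fix $p\ge1$, and let $v_1,\dots,v_p$ be independent uniform vertices, independent of everything else. For $\tau\in(-1,1)^p$ put
\[
\Theta_\tau(x)=\sum_{\sigma=\pm1}\frac{e^{B\sigma}}{2\cosh B}\prod_{j=1}^p(1+\tau_j\sigma x_{v_j}).
\]
Up to a constant factor, this is the weight contributed by an extra spin $\sigma$ joined to $v_1,\dots,v_p$. For a polynomial $f$ in the overlaps of the first $k$ replicas, define
\begin{equation}\label{eq:Psi}
\Psi_{n,f}(\tau)=\E\,\frac{\big\la f\cdot x^1_{v_1}\cdots x^1_{v_p}\prod_{l=1}^k\Theta_\tau(x^l)\big\ra}{\la\Theta_\tau\ra^k}.
\end{equation}
The following lemma is where part I is used.

\begin{lemma}\label{lem:star}
Let $\ell_1,\dots,\ell_p$ be positive integers, all equal to $1$ if $B\ne0$. Let $\tau_1,\dots,\tau_p$ be independent, with $\tau_j$ a product of $\ell_j$ independent copies of $\theta$. For every bounded continuous $\chi$ there is a number $L(\chi)$, determined by $\nu$, such that for every $f$
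\[
\E_\tau\big[\chi(\tau)\Psi_{n,f}(\tau)\big]-L(\chi)\,\E\la f\ra\longrightarrow0 .
\]
\end{lemma}

Let $\kappa_j=\frac{d^j}{dB^j}\log\cosh B$, the $j$th cumulant of a single spin in the field $B$. For a function $f$ of $k$ replicas, define a function of $k+1$ replicas by
\[
\cD_jf=f\cdot\Big(1+\sum_{l=2}^kR_{1l}^j-kR_{1,k+1}^j\Big).
\]

\begin{lemma}\label{lem:coeff}
The coefficient of $\tau_1\cdots\tau_p$ in the Taylor series of $\Psi_{n,f}$ at $0$ is
\begin{equation}\label{eq:coeff}
\sum_{\{I_1,\dots,I_m\}}\kappa_{|I_1|}\cdots\kappa_{|I_m|}\;\E\big\la\cD_{|I_m|}\cdots\cD_{|I_1|}f\big\ra ,
\end{equation}
where the sum is over the set partitions of $[p]$.
\end{lemma}

\begin{lemma}\label{lem:muntz}
Let $\mathcal N=\{j\ge1:\kappa_j\ne0\}$. If $B=0$, then $\mathcal N$ is the set of positive even integers. If $B\ne0$, then the constants and the functions $q\mapsto q^j$, $j\in\mathcal N$, span a dense subspace of $C[-1,1]$.
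\end{lemma}

We also need the following form of Panchenko's theorem. It combines \cite{PanU} with the Dovbysh--Sudakov representation; see \cite[Chapters 1 and 2]{PanB}.

\begin{thm}[Panchenko]\label{thm:pan}
Consider a random symmetric positive semidefinite array indexed by $\mathbb N\times\mathbb N$, with entries in $[-1,1]$, whose law is invariant under finite permutations of $\mathbb N$. Suppose that its off-diagonal entries $q_{ll'}$ satisfy \eqref{eq:GG}. Then $q_{12}\ge\min(q_{13},q_{23})$ almost surely. The law of the off-diagonal array is determined by the law of $q_{12}$, and it is a weak limit of overlap arrays of Ruelle probability cascades.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part II]
In case (a), choose $J_0\ne0$ in the support of $J$ and let $S=\{\tanh^\ell(\beta J_0):\ell\ge1\}$. In case (b), let $S$ be the image of the support of $J$ under $J\mapsto\tanh(\beta J)$. In both cases $S$ has an accumulation point in $(-1,1)$. Moreover, each point of $S^p$ lies in the support of one of the laws of $\tau$ allowed in Lemma~\ref{lem:star}.

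Let $U\subset(-1,1)$ be a compact interval whose interior contains $0$ and this accumulation point. On $U^p$, the polynomial $\Theta_\tau$ is bounded below by a positive constant, whatever the $p$ spins are. So there is a bounded connected complex neighborhood $\Omega$ of $U$, depending on $p$, such that $\operatorname{Re}\Theta_\tau$ is bounded below by a positive constant on $\Omega^p$. The functions $\Psi_{n,f}$ are therefore holomorphic on $\Omega^p$ and bounded uniformly in $n$.

Take any subsequence. By compactness and Montel's theorem, it has a further subsequence along which the array $(R_{ll'})$ converges in law, and $\Psi_{n,f}\to\Psi_f$ locally uniformly for every $p$ and every polynomial $f$. Write $\E_\infty$ for expectation under the limiting array.

Apply Lemma~\ref{lem:star} with functions $\chi\ge0$ supported in shrinking neighborhoods of a point $\tau\in(S\cap\operatorname{int}U)^p$. By continuity,
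\begin{equation}\label{eq:factor}
\Psi_f(\tau)=\Psi_1(\tau)\,\E_\infty f ,
\end{equation}
and the value $\Psi_1(\tau)$ is determined by $\nu$. By the identity theorem, applied to one coordinate at a time, both statements extend to all of $\Omega^p$. Let $a_p$ be the coefficient of $\tau_1\cdots\tau_p$ in $\Psi_1$. It does not depend on the subsequence. Lemma~\ref{lem:coeff} and \eqref{eq:factor} give
\begin{equation}\label{eq:key}
\sum_{\{I_1,\dots,I_m\}}\kappa_{|I_1|}\cdots\kappa_{|I_m|}\;\E_\infty\big[\cD_{|I_m|}\cdots\cD_{|I_1|}f\big]=a_p\,\E_\infty f .
\end{equation}

We claim that for each $p\in\mathcal N$ there is a number $\gamma_p$, independent of the subsequence, with
\begin{equation}\label{eq:induct}
\E_\infty[\cD_pf]=\gamma_p\,\E_\infty f\qquad\text{for every polynomial }f .
\end{equation}
Assume this for all smaller elements of $\mathcal N$. In \eqref{eq:key}, a partition contributes only if all its part sizes lie in $\mathcal N$. If it has at least two parts, the induction hypothesis applies to each operator in turn, and the contribution is $\prod_I(\kappa_{|I|}\gamma_{|I|})\,\E_\infty f$. The one remaining term is $\kappa_p\E_\infty[\cD_pf]$, and $\kappa_p\ne0$. This proves \eqref{eq:induct}, with $\gamma_p$ defined recursively by
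\begin{equation}\label{eq:moments}
a_p=\sum_{\{I_1,\dots,I_m\}}\ \prod_{j=1}^m\kappa_{|I_j|}\gamma_{|I_j|}.
\end{equation}
Taking $f=1$ and $k=1$ in \eqref{eq:induct} shows that $\gamma_p=1-\E_\infty R_{12}^p$. With this value, \eqref{eq:induct} is exactly \eqref{eq:GG} for the array $(R_{ll'})$ and $g(q)=q^p$.

In case (b), Lemma~\ref{lem:muntz} extends \eqref{eq:GG} to all continuous $f$ and $g$, and hence to all bounded measurable ones. It also shows that the numbers $\gamma_p$ determine the law of $R_{12}$. In case (a) the same conclusions hold for the array $(R_{ll'}^2)$, which is positive semidefinite by the Schur product theorem.

Apply Theorem~\ref{thm:pan} to $(R_{ll'})$ in case (b), and to $(R_{ll'}^2)$ in case (a). The limiting array $(q_{ll'})$ is ultrametric, and its law does not depend on the subsequence. Hence the whole sequence converges.
\end{proof}

\section{Proofs of the lemmas}\label{sec:lemmas}

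\subsection{Proof of Lemma \ref{lem:basic}}

Let $d_T$ be the largest degree in $T$, counting dangling edges. Suppose that $V_i$ changes when an edge $(u,v)$ is added, or when the spin at $u$ is changed. Then, before or after the change, $i$ has pattern $T$ and its ball contains $u$ or $v$. So $i$ is joined to $u$ or $v$ by a path of length at most $r$ whose vertices all have degree at most $d_T$. The number of such $i$ is bounded in terms of $d_T$ and $r$. This proves (a).

The first claim of (b) is immediate for soft systems. For the hard-core model, (a) shows that the conditional probability of $x_u=1$, given all other spins, is at most $\lambda(1)e^C/(\lambda(0)+\lambda(1)e^C)<1$. This also bounds $\la x_ux_v\ra$. The second claim follows from (a) and $\psi_e\ge0$.

By (b), adding an edge $e$ changes $\log Z_G(\eps)$ by at most $\xi_e+C$ in absolute value. The Poincar\'e inequality for Poisson processes \cite{LP} then gives $\operatorname{Var}\log Z_{\widehat G_n}(\eps)=O(n)$. The graphs $G_n$ and $\widehat G_n$ can be coupled so that they differ in $O(1)$ edges in expectation, with the matrices chosen afterwards. This proves (c). \qed

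\subsection{Proof of Lemma \ref{lem:interp}}

Differentiate in the Poisson intensities. Since $\sum_{u,v}|\partial_tM_t(u,v)|\le2N$, Lemma~\ref{lem:basic}(b) gives
\[
\partial_t\Phi=\frac c{2N}\sum_{u,v}\partial_tM_t(u,v)\;\E\log\big(1-\la K(x_u,x_v)\ra\big)+O(\eps),
\]
where $K$ is a fresh matrix. The power series of the logarithm is dominated by $\xi$, so
\[
\E\log\big(1-\la K(x_u,x_v)\ra\big)=-\sum_{r\ge1}\frac1r\,\E\Big\la\cK_r\big((x_u^l)_{l\le r},(x_v^l)_{l\le r}\big)\Big\ra .
\]
Now $\partial_tM_t(u,v)=1/N-\ind\{v\in b\}/|b|$ for $u\in b$. Summing over $u$ and $v$ yields
\[
\partial_t\Phi=\frac c2\sum_{r\ge1}\frac1r\,\E\Big\la\sum_b\frac{|b|}N|Q_r^b|_r^2-|Q_r|_r^2\Big\ra+O(\eps).
\]
Since $Q_r=\sum_b\frac{|b|}NQ_r^b$, the series equals $D(t,\eps)$. \qed

\subsection{Proof of Lemma \ref{lem:cavity}}\label{sec:cavity}

Let $T$ have $k$ vertices and dangling edges $e=1,\dots,m$, with $e$ attached at $u(e)$. Let $\pi_T$ be the probability that the root of the Galton--Watson tree has pattern $T$. In this proof, $o(1)$ tends to zero as the smallest block size tends to infinity, uniformly in $t$ and in the partition.

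\smallskip\noindent\emph{Step 1: inserting the pattern.}
Embed $T$ at random in $[N]$, independently of $G(t)$. Send the root to a uniform vertex $i$. Send each child of a vertex, and the free end $v_e$ of each dangling edge, to a vertex chosen by one step of the Markov chain $M_t$. The images are distinct with probability $1-o(1)$. Let $\mathcal I$ be the event that the images of the $k$ vertices of $T$ are isolated in $G(t)$. Let $G^+$ be $G(t)$ together with the embedded edges, which receive fresh matrices. The Mecke formula \cite{LP} gives
\begin{equation}\label{eq:mecke}
\partial_\eps\Phi=\frac1N\sum_js_j\,\E\la V_j\ra=\pi_Te^{ck}\;\E\big[s_i\,\ind_{\mathcal I}\,\la V_i\ra_{G^+}\big]+o(1).
\end{equation}
Indeed, $i$ has pattern $T$ exactly when such an embedded copy is present and no other edge touches its $k$ vertices. The intensity of a copy is $c$ to the power of its number of edges, times its probability under the chain. That power of $c$, divided by the number of symmetries of the pattern, is $\pi_Te^{ck}$.

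Let $w$ be the untilted Gibbs measure on $T$ without its dangling edges. For a probability measure $\rho$ on $\cX^m$, define
\[
y(\rho)=\sum_{a\in\cX^T}w(a)\int\prod_{e=1}^m\psi_e(a_{u(e)},z_e)\,\rho(dz).
\]
Define $y_F(\rho)$ in the same way, with the extra factor $F$ in the sum. Take $\rho$ to be the law of $(x_{v_1},\dots,x_{v_m})$ under the tilted Gibbs measure on $G(t)$. By Lemma~\ref{lem:basic}(a), inserting the pattern changes the exponent of the tilt by $O(\eps)$, uniformly in $x$. So, on $\mathcal I$ and when the images are distinct,
\begin{equation}\label{eq:ratio}
\la V_i\ra_{G^+}=\frac{y_F(\rho)}{y(\rho)}+O(\eps).
\end{equation}

\smallskip\noindent\emph{Step 2: a polynomial approximation.}
We have $|y_F|\le y\le2^m$. Therefore
\[
P_L(\rho)=2^{-m}y_F\sum_{j=0}^{L-1}(1-2^{-m}y)^j\qquad\text{satisfies}\qquad\Big|\frac{y_F}y-P_L\Big|\le(1-2^{-m}y)^L .
\]
For soft systems $y\ge\exp(-\sum_e\xi_e)$. For the hard-core model, $y$ is at least the $w$-probability of the empty configuration. In both cases the expected error is at most some $\eta_L$, uniformly in $\rho$, and $\eta_L\to0$ as $L\to\infty$.

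Write the polynomial $P_L(\rho)$ using $L$ replicas, and expand each $\psi_e=1-K_e$. The result is a finite linear combination of terms
\[
\Big\la\prod_{e=1}^m\ \prod_{l\in A_e}K_e\big(a^l_{u(e)},x^l_{v_e}\big)\Big\ra,\qquad A_e\subset[L].
\]
The coefficients are bounded and depend only on the matrices of the non-dangling edges.

Condition on $G(t)$ and on the blocks containing all the images. The images are then independent, each uniform in its block. Let $b_e$ be the block of $v_e$. Averaging over $K_e$ and $v_e$ turns the $e$th factor into a coordinate of the vector $\cK_{|A_e|}Q^{b_e}_{A_e}$; an empty $A_e$ gives the factor $1$. Let $\cK Q^b$ denote the family of vectors $(\cK_{|A|}Q_A^b)_{A\subset[L]}$. We conclude that the conditional expectation of $P_L(\rho)$ is
\begin{equation}\label{eq:W}
\big\la W_L(\cK Q^{b_1},\dots,\cK Q^{b_m})\big\ra ,
\end{equation}
where $W_L$ is a polynomial that depends only on $L$, the test function and the spin system.

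Under the same conditioning, $\mathcal I$ is independent of $P_L(\rho)$. Its probability is a product of $k$ proportions of isolated vertices in blocks. A second moment computation shows that each proportion is $e^{-c}+o(1)$ in $L^2$. So $\ind_{\mathcal I}$ may be replaced by $e^{-ck}$.

\smallskip\noindent\emph{Step 3: removing the dependence on the blocks.}
The matrix $\cK_r$ is positive semidefinite with diagonal entries at most $1$. The Cauchy--Schwarz inequality thus gives $\|\cK_rz\|_\infty\le|z|_r$ for every vector $z$. Since $M_t$ is doubly stochastic, each $v_e$ is uniform on $[N]$, and it is independent of $G(t)$. Hence
\[
\E\big\la\|\cK_{|A|}(Q_A^{b_e}-Q_A)\|_\infty\big\ra\le\sqrt{|A|\,D(t,\eps)} .
\]
The polynomial $W_L$ is Lipschitz on bounded sets, so each $Q^{b_e}$ in \eqref{eq:W} may be replaced by $Q$ at a cost $C_L\sqrt D$. After this replacement, \eqref{eq:W} does not depend on the embedding. Combining \eqref{eq:mecke}--\eqref{eq:W}, we obtain
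\begin{equation}\label{eq:cavity}
\Big|\partial_\eps\Phi-\pi_T\Big(\frac1N\sum_js_j\Big)\E\big\la W_L(\cK Q,\dots,\cK Q)\big\ra\Big|\le C(\eta_L+|\eps|)+C_L\big(\sqrt D+o(1)\big).
\end{equation}
The main term vanishes when $\sum_js_j=0$. Choose first $L$ and then $\delta$. \qed

\subsection{Proof of Lemma \ref{lem:star}}

A \emph{spider} in $G_n$ consists of a center and $p$ ordered paths from it, of lengths $\ell_1,\dots,\ell_p$, that are otherwise disjoint. The far ends $v_1,\dots,v_p$ of the paths are its \emph{tips}, and its other vertices form its \emph{body}. We require that no edge outside the spider touches the body. A spider has $m=\sum_j\ell_j$ edges and $h=m+1-p$ body vertices. Let $\tau_j$ be the product of the numbers $\theta_e=\tanh(\beta J_e)$ along the $j$th path, and put
\[
Y_n(x)=\frac1n\sum_{\text{spiders}}\chi(\tau)\,x_{v_1}\cdots x_{v_p}.
\]
Each vertex is the center of at most $p!$ spiders, so $Y_n$ is the spatial average of a local function. By part I of Theorem~\ref{thm:main}, $\E\la|Y_n-Y|\ra\to0$ for a constant $Y$ determined by $\nu$. Since $f$ is bounded,
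\begin{equation}\label{eq:decouple}
\E\la f\,Y_n(x^1)\ra=Y\,\E\la f\ra+o(1).
\end{equation}

We compute the left side in a second way. There are $(1+o(1))n^{m+1}$ positions for a spider. Fix one. If $G$ is a graph in which the body is isolated, let $G^+$ be $G$ with the edges of the spider added. The probability that $G_n=G^+$ is $(c/(n-c))^m$ times the probability that $G_n=G$. Consequently
\[
\E\la f\,Y_n(x^1)\ra=c^m\,\E\Big[\ind\{\text{the body is isolated in }G_n\}\,\chi(\tau)\,\la f\cdot x^1_{v_1}\cdots x^1_{v_p}\ra_{G_n^+}\Big]+o(1),
\]
where the position is uniformly random and the new edges have fresh couplings.

Changing the body spins changes $f$ by $O(1/n)$, so up to this error we may sum them out. An edge has weight proportional to $1+\theta_exx'$. When $B=0$, summing out a vertex of degree two replaces its two edges by one, and multiplies their values of $\theta$. When $B\ne0$ the body consists of the center alone. In both cases, summing out the body leaves a constant multiple of $\Theta_\tau(x)$. Thus $\la f\cdot x^1_{v_1}\cdots x^1_{v_p}\ra_{G_n^+}$ equals the ratio in \eqref{eq:Psi}, computed in $G_n$, up to $O(1/n)$.

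That ratio is bounded by $\|f\|_\infty$ and does not depend on the position of the body. The proportion of isolated vertices in $G_n$ tends to $e^{-c}$ in probability. Averaging over the position gives
\[
\E\la f\,Y_n(x^1)\ra=c^me^{-ch}\,\E_\tau\big[\chi(\tau)\Psi_{n,f}(\tau)\big]+o(1).
\]
Together with \eqref{eq:decouple}, this proves the lemma with $L(\chi)=c^{-m}e^{ch}Y$. \qed

\subsection{Proof of Lemma \ref{lem:coeff}}

For $I\subset[p]$ write $\tau_I=\prod_{j\in I}\tau_j$ and $x_I=\prod_{j\in I}x_{v_j}$. The required coefficient is unchanged if we work modulo $\tau_1^2,\dots,\tau_p^2$. Then $1+\tau_j\sigma x_{v_j}\equiv\exp(\tau_j\sigma x_{v_j})$, and the definition of cumulants gives
\[
\Theta_\tau(x)\equiv\frac{\cosh(B+\sum_j\tau_jx_{v_j})}{\cosh B}\equiv\exp\Big\{\sum_{\emptyset\ne I\subset[p]}\kappa_{|I|}\,\tau_I\,x_I\Big\}.
\]
So the ratio in \eqref{eq:Psi} is the average of $f\cdot x^1_{[p]}$ under $\mu_n$ tilted by $\exp\{\sum_Iz_Ix_I\}$, where $z_I=\kappa_{|I|}\tau_I$. Its coefficient of $\tau_{[p]}$ is therefore the sum over set partitions $\{I_1,\dots,I_m\}$ of $\prod_j\kappa_{|I_j|}$ times the derivative $\partial_{z_{I_m}}\cdots\partial_{z_{I_1}}$ of this average at $z=0$.

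Differentiating the average of a function of $k'$ replicas in $z_I$ multiplies that function by
\[
\sum_{l=1}^{k'}x_I^l-k'x_I^{k'+1},
\]
and so adds one replica. Write $x^1_{[p]}=\prod_jx^1_{I_j}$, and combine $x^1_{I_j}$ with the factor produced by $\partial_{z_{I_j}}$. The parts $I_j$ involve disjoint sets of the independent vertices $v_1,\dots,v_p$, and $f$ involves none of them. The average of $x_I^1x_I^l$ over these vertices is $R_{1l}^{|I|}$, which equals $1$ for $l=1$. Hence each derivative acts as the operator $\cD_{|I_j|}$, and \eqref{eq:coeff} follows. \qed

\subsection{Proof of Lemma \ref{lem:muntz}}

We have $\kappa_1=\tanh B$. For $j\ge2$, the partial fraction expansion of $\tanh$ gives
\[
\kappa_j=(-1)^{j-1}(j-1)!\sum_{l\in\mathbb Z}\big(B-\mathrm i\pi(l+\tfrac12)\big)^{-j}.
\]
If $B=0$, the terms cancel for odd $j$ and all have the same sign for even $j$.

If $B\ne0$, write $B+\mathrm i\pi/2=\varrho e^{\mathrm i\omega}$, so that $\sin2\omega\ne0$. The two terms of largest modulus dominate, and the sum equals $2\varrho^{-j}(\cos j\omega+o(1))$ as $j\to\infty$. The addition formula for the sine gives
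\[
|\cos j\omega|+|\cos(j+2)\omega|\ge|\sin2\omega| .
\]
So for every large $j$, at least one of $j$ and $j+2$ belongs to $\mathcal N$. Hence $\sum1/j$ diverges over the even elements of $\mathcal N$, and also over the odd elements. Apply the M\"untz--Sz\'asz theorem on $[0,1]$ to the even and odd parts of a continuous function separately. \qed

\section{Proof of Theorem \ref{thm:MP}}\label{sec:MP}

We use two standard properties of Ruelle probability cascades \cite{PanB}. Let $X_\alpha$ be a fixed bounded function of independent variables placed on the path to $\alpha$, independent of the weights.
\begin{enumerate}
\item[(i)] Sampling $\alpha^1,\alpha^2,\dots$ with probabilities proportional to $w_\alpha e^{X_\alpha}$, instead of $w_\alpha$, does not change the averaged law of the depths at which their paths separate.
\item[(ii)] The quantity $\E\log\sum_\alpha w_\alpha e^{X_\alpha}$ is additive over independent arrays of this form.
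\end{enumerate}
Both are applied conditionally on the graph and its matrices, so boundedness follows from softness.

It suffices to prove the theorem for a test function $V$, because $\nu^r_\ft$ and $\nu$ give the same law to the marked ball. Fix a trial $\ft$. On $[n]$, take the Poisson multigraph of mean degree $c(1-t)$. In addition, join each vertex to a Poisson$(ct)$ number of fresh sites, by edges with fresh matrices. This is the interpolation of \cite{FL,PT}. A pair $(\alpha,x)$ has weight equal to the product of $w_\alpha$, the Gibbs weight of $x$ on the multigraph, the factors $\psi_e(x_{u(e)},m^e_\alpha)$ of the edges to sites, and the tilt $\exp\{\eps\sum_iV_i(x)\}$. Here $V_i$ is computed from the multigraph alone. Let $\widehat\Phi(t,\eps)$ be the expected logarithm of the total weight, divided by $n$.

For replicas $(\alpha^l,x^l)$, put $\widehat Q_A=\E_m\bigotimes_{l\in A}m_{\alpha^l}$, where the expectation is over a fresh site $m$. This depends only on the depths at which the paths to the $\alpha^l$ separate. By (i), the family $(\widehat Q_A)$ has the same law under $\E\la\cdot\ra$ as under the cascade itself.

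Take $\eps=0$. The expansion in the proof of Lemma~\ref{lem:interp} gives
\begin{align*}
\partial_t\widehat\Phi(t,0)&=\frac c2\sum_{r\ge1}\frac1r\,\E\big\la|Q_r|_r^2-2\,Q_r^{\mathsf T}\cK_r\widehat Q_r\big\ra\\
&=\frac c2\,\widehat D(t)+\frac c2\,\E\log\sum_\alpha w_\alpha\psi(m_\alpha,m'_\alpha),
\end{align*}
where $\widehat D(t)=\sum_{r\ge1}r^{-1}\E\la|Q_r-\widehat Q_r|_r^2\ra\ge0$. We have $\widehat\Phi(0,0)=\phi_n(0)$. By (ii), $\widehat\Phi(1,0)$ is the first term of \eqref{eq:MP}. Therefore
\begin{equation}\label{eq:sumrule}
\frac c2\int_0^1\widehat D(t)\,dt=\cP(\ft)-\phi_n(0).
\end{equation}

Now take $\ft=\ft_j$ and $n=j$, and write $\widehat\Phi_j$ and $\widehat D_j$ for the corresponding quantities. The right side of \eqref{eq:sumrule} tends to zero. So we can choose $t_j\to0$ with $\widehat D_j(t_j)\to0$. We evaluate $\partial_\eps\widehat\Phi_j(t_j,0)=n^{-1}\sum_i\E\la V_i\ra$ in two ways.

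First, an edge of either kind changes the logarithm of the total weight by at most $\xi_e+C$. Hence $|\widehat\Phi_j(t,\eps)-\phi_j(\eps)|\le Ct$ for $|\eps|\le1$, uniformly in the trial. It follows that $\widehat\Phi_j(t_j,0)\to\phi$ and $\limsup_j\widehat\Phi_j(t_j,\eps)\le\bar\phi(\eps)$. Convexity and Proposition~\ref{prop:diff} now give
\begin{equation}\label{eq:first}
\partial_\eps\widehat\Phi_j(t_j,0)\longrightarrow\bar\phi'(0)=\nu(V).
\end{equation}

Second, repeat Steps 1 and 2 of Section~\ref{sec:cavity} with a single block and $\eps=0$. Call a vertex isolated if it has no edge of either kind, which again has probability $e^{-c}+o(1)$. Two small changes occur. Copies of $T$ that carry an edge to a site contribute $O(t_j)$, and the intensity of a copy is multiplied by $1-O(t_j)$. Thus, for fixed $L$,
\[
\partial_\eps\widehat\Phi_j(t_j,0)=\pi_T\,\E\big\la W_L(\cK Q,\dots,\cK Q)\big\ra+O(\eta_L)+o(1).
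\]
Since $\widehat D_j(t_j)\to0$, the estimate in Step 3 allows us to replace $Q$ by $\widehat Q$. By (i), we may then sample the $\alpha^l$ from the cascade itself. Reversing the expansion of Step 2 shows that the resulting expectation is $\E P_L(\rho)$, where
\[
\rho=\sum_\alpha w_\alpha\bigotimes_em^e_\alpha
\]
and $e$ runs over the dangling edges of $T$. By the definition of $\nu^r_{\ft_j}$, we have $\pi_T\,\E[y_F(\rho)/y(\rho)]=\nu^r_{\ft_j}(V)$. Hence
\[
\limsup_j\big|\partial_\eps\widehat\Phi_j(t_j,0)-\nu^r_{\ft_j}(V)\big|\le C\eta_L .
\]
Let $L\to\infty$ and compare with \eqref{eq:first}. \qed

\begin{thebibliography}{99}\small

\bibitem{AC} A. Auffinger and W.-K. Chen, On concentration properties of disordered Hamiltonians, \emph{Proc. Amer. Math. Soc.} 146 (2018).

\bibitem{BD} A. Basak and A. Dembo, Ferromagnetic Ising measures on large locally tree-like graphs, \emph{Ann. Probab.} 45 (2017).

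\bibitem{BDS} A. Basak, A. Dembo and A. Sly, Potts and random cluster measures on locally regular-tree-like graphs, arXiv:2312.16008.

\bibitem{BGT} M. Bayati, D. Gamarnik and P. Tetali, Combinatorial approach to the interpolation method and scaling limits in sparse random graphs, \emph{Ann. Probab.} 41 (2013).

\bibitem{CEJ} A. Coja-Oghlan, C. Efthymiou and N. Jaafari, Local convergence of random graph colorings, \emph{Combinatorica} 38 (2018).

\bibitem{CP} A. Coja-Oghlan and W. Perkins, Spin systems on Bethe lattices, \emph{Comm. Math. Phys.} 372 (2019).

\bibitem{DM} A. Dembo and A. Montanari, Ising models on locally tree-like graphs, \emph{Ann. Appl. Probab.} 20 (2010).

\bibitem{DSF} L. De Sanctis and S. Franz, Self-averaging identities for random spin systems, in \emph{Spin Glasses: Statics and Dynamics}, Birkh\"auser, 2009.

\bibitem{FL} S. Franz and M. Leone, Replica bounds for optimization problems and diluted spin systems, \emph{J. Stat. Phys.} 111 (2003).

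\bibitem{Gam} D. Gamarnik, Right-convergence of sparse random graphs, \emph{Probab. Theory Related Fields} 160 (2014).

\bibitem{GG} S. Ghirlanda and F. Guerra, General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity, \emph{J. Phys. A} 31 (1998).

\bibitem{GT} F. Guerra and F. L. Toninelli, The high temperature region of the Viana--Bray diluted spin glass model, \emph{J. Stat. Phys.} 115 (2004).

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{MP} M. M\'ezard and G. Parisi, The Bethe lattice spin glass revisited, \emph{Eur. Phys. J. B} 20 (2001).

\bibitem{MMS} A. Montanari, E. Mossel and A. Sly, The weak limit of Ising models on locally tree-like graphs, \emph{Probab. Theory Related Fields} 152 (2012).

\bibitem{MR} A. Montanari and M. Ren, Free energy of Ising models under a spectral condition, arXiv:2608.06500.

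\bibitem{NSS} D. Nam, A. Sly and Y. Sohn, One-step replica symmetry breaking of random regular NAE-SAT, \emph{Proc. 62nd IEEE Symposium on Foundations of Computer Science} (2021).

\bibitem{Pan10} D. Panchenko, The Ghirlanda--Guerra identities for mixed $p$-spin model, \emph{C. R. Math. Acad. Sci. Paris} 348 (2010).

\bibitem{PanU} D. Panchenko, The Parisi ultrametricity conjecture, \emph{Ann. of Math.} 177 (2013).

\bibitem{PanB} D. Panchenko, \emph{The Sherrington--Kirkpatrick Model}, Springer, 2013.

\bibitem{Pan15} D. Panchenko, Hierarchical exchangeability in diluted spin glass models, \emph{Probab. Theory Related Fields} 161 (2015).

\bibitem{Pan26} D. Panchenko, The M\'ezard--Parisi formula for diluted Potts models, arXiv:2611.20345.

\bibitem{PT} D. Panchenko and M. Talagrand, Bounds for diluted mean-fields spin glass models, \emph{Probab. Theory Related Fields} 130 (2004).

\bibitem{Shr} C. Shriver, Typical sofic entropy and local limits for free group shift systems, arXiv:2308.08041.

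\bibitem{SS} A. Sly and Y. Sohn, Local geometry of NAE-SAT solutions in the condensation regime, \emph{Proc. 56th ACM Symposium on Theory of Computing} (2024).

\bibitem{Tal} M. Talagrand, Parisi measures, \emph{J. Funct. Anal.} 231 (2006).

\bibitem{VB} L. Viana and A. J. Bray, Phase diagrams for dilute spin glasses, \emph{J. Phys. C} 18 (1985).

\end{thebibliography}

\end{document}
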